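# Reductions of an abelian variety meet every hypersurface of $\mathcal A_g$ up to isogeny

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties of dimension $g$.

**Theorem.** *Let $g\ge2$, let $K$ be a number field, and let $D\subset\mathcal A_{g,K}$ be a geometrically irreducible hypersurface. If $g=2$, assume that $D$ is not special. Let $\mathcal D$ be the closure of $D$ in $\mathcal A_{g,\mathcal O_K}$. For every $g$-dimensional abelian variety $A/K$, there are infinitely many primes $\mathfrak p$ such that $A \bmod\mathfrak p$ is geometrically isogenous to a member of $\mathcal D(\overline{\mathbb F}_{\mathfrak p})$.*

The closed Torelli locus is a hypersurface in $\mathcal A_4$, and the Torelli map on curves of compact type is proper over $\mathbb Z$. This gives:

**Corollary.** *Every abelian fourfold over a number field is, modulo infinitely many primes, geometrically isogenous to the Jacobian of a stable curve of compact type.*

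By contrast, some abelian fourfolds over $\overline{\mathbb Q}$ are isogenous to no such Jacobian [Ts].

**Previous results.** Over number fields, the results I know all concern *special* divisors. Charles [Ch] treated pairs of elliptic curves, and Shankar–Tang [ST] treated Hilbert modular surfaces. Shankar–Shankar–Tang–Tayou [SSTT] and Tayou [Ta] treated orthogonal Shimura varieties, including $\mathcal A_2$.

In characteristic $p$, special divisors were treated by Chai–Oort [CO], Maulik–Shankar–Tang [MST, MST2] and Jiang–Shankar–Yang [JSY]. Non-special subvarieties have been treated there in products of modular curves (Asvin G.) and in Hilbert modular surfaces at split primes (Asvin G.–He–Shankar [AHS]).

The introduction of [AHS] records the "just-likely intersection" conjecture and its number field analogue, and singles out the Corollary as a conjectural consequence. The Theorem proves the predicted infinitude for an arbitrary number field point and an arbitrary divisor of $\mathcal A_g$, $g\geq3$. There is no hypothesis on the endomorphisms or the reduction of $A$. We do not treat function fields, and we do not claim that the intersection points are dense in $\mathcal D$.

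**Method.** We follow the strategy of [MST]: compare a global intersection number with the contributions of finitely many places, along Hecke operators chosen to avoid very close approximations. In [MST] the local terms are controlled by lattices of special endomorphisms, which a general divisor does not have. We use two replacements.

* At a fixed place, and for suitable operators, a Hecke translate very close to $D$ is comparably close to a fixed subvariety of codimension two (Proposition 5).
* Subvarieties of codimension two contribute an arbitrarily small fraction of the global intersection number (Proposition 4).

The first statement adapts a Galois trick of Boxall and Edixhoven's use of intersections with Hecke translates (§6), ideas of Tate–Voloch and Scanlon (§7), and Habegger's idea [Ha] of applying the Pila–Wilkie method to approximations (§§5, 8).

## 2. Setup

### 2.1. The hypothesis to be contradicted

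Write $S=\mathcal A_g$ and $N=\dim S$. Let $\overline S$ be the minimal compactification, with boundary $\partial$.

The hypersurface $D$ is Hodge generic. Otherwise it is special, so $g\ge3$, and a tangent space of $D$ is a hyperplane $\{X:\operatorname{tr}(XP)=0\}$ of symmetric matrices closed under $(X,Y)\mapsto X\overline YX$. After a unitary change of basis, $P$ is diagonal. Take $X=E_{12}+E_{21}+E_{13}+E_{31}$ and $Y=E_{23}+E_{32}$. Then $X\overline YX=2E_{11}$, so $P_{11}=0$. By symmetry $P=0$, a contradiction.

The Hodge bundle $\omega$ generates $\operatorname{Pic}(S)_{\mathbb Q}$ (see [Fr] for $g\ge3$; the case $g=2$ is classical). So $D$ is the zero set of a modular form $f$, which we take to have Fourier coefficients in $\mathcal O_K$. Replacing $f$ by a power, assume that its weight $w$ is even and that $\omega^w$ is very ample on $\overline S$ over $\mathbb Z$. Let $s=(s_i)$ be a $\mathbb Z$-basis of its sections, and let $h$ be the associated Weil height. A *form of degree $k$* means a modular form of weight $kw$.

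After an isogeny and an extension of $K$, we may assume that $A$ is principally polarized and semistable. Let $x\in S(K)$ be its moduli point.

For each place $v$ fix an embedding $\overline K\subset\overline K_v$, and put $d_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. For a nonzero form $\Phi$ over $K$ put
$$\lambda_{\Phi,v}=-\log\bigl(|\Phi|_v/\max_i|s_i|_v^{\deg\Phi}\bigr).$$
This is bounded below, and is nonnegative for almost all $v$. If $X$ is a finite Galois-stable multiset on which $\Phi$ has no zero, the product formula gives
$$\sum_vd_v\sum_{y\in X}\lambda_{\Phi,v}(y)=\deg\Phi\sum_{y\in X}h(y).\tag{1}$$

**Suppose the Theorem fails.** Outside finitely many primes, $f$ cuts out $\mathcal D$. So there is a finite set $\Sigma$ of places, containing the archimedean and the bad ones, such that
$$\lambda_{f,v}(y)=0\quad\text{for all }v\notin\Sigma\text{ and all }y\in S(\overline K)\text{ isogenous to }x.\tag{2}$$

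For a closed $K$-subvariety $W\subset S$, choose forms $P_j$ of one degree whose common zero set is $W\cup\partial$. Put
$$\lambda_{W,v}=\max(1,\min_j\lambda_{P_j,v}),\qquad b_v=\lambda_{\emptyset,v}.$$
We often omit $v$. By the Nullstellensatz, $W\subset W'$ implies $\lambda_W\ll\lambda_{W'}$. In particular $b\ll\lambda_W$. Call $W$ *small* if it has codimension at least two.

### 2.2. Hecke operators

Let $\Lambda=H_1(A,\mathbb Z)$. Each self-dual lattice in $\Lambda_{\mathbb Q}$ defines a point isogenous to $x$, compatibly with the Galois action on Tate modules. For $t\in\mathrm{Sp}_{2g}(\mathbb Q)$, let $T_tx$ be the multiset of points given by the $\mathrm{Sp}_{2g}(\mathbb Z)$-orbit of $t\Lambda$. The correspondences $T_t$ commute, are symmetric, and are finite étale on the moduli stack.

For a product $T$ of such operators, $T\varphi(z)$ denotes the **average** of $\varphi$ over $Tz$. Hecke correspondences extend to minimal compactifications, preserving $\omega$ and $\partial$. Thus the norm $\mathrm N_T\Phi$ is a form of degree $\deg T\deg\Phi$, and for fixed $T$,
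$$T\lambda_\Phi=\frac{\lambda_{\mathrm N_T\Phi}}{\deg T}+O(1),\qquad Tb\ll b,\qquad Th=h+O(1).\tag{3}$$

For a prime $n$, let $T_n$ be the operator given by the lattices
$$\Lambda_u=\mathbb Z\,\frac un+\{u'\in\Lambda:\langle u,u'\rangle\equiv0 \bmod n\},\qquad u\in\Lambda\smallsetminus n\Lambda .$$
Each line in $\Lambda/n$ gives $n$ lattices, so $\deg T_n\ge n^{2g}$. Any vector of $\Lambda_u\smallsetminus\Lambda$ determines $\Lambda_u$.

Let $\|T\|_0$ be the norm of $T$ on functions of mean zero in $L^2(S(\mathbb C))$. By [COU], $\|T_n\|_0\ll n^{-\theta}$ for some $\theta>0$. Also, for a fixed prime $\ell$ and $t\in\mathrm{Sp}_{2g}(\mathbb Z[1/\ell])$, we have $\|T_t\|_0\to0$ as $\|t\|_\ell\to\infty$.

**Lemma 1.** *Fix a hypersurface $Z\subset S_{\mathbb C}$ and a point $z$. For $0<\rho\le1$, the proportion of $Tz$ within invariant distance $\rho$ of $Z$ is $O(\rho^2+\|T\|_0\rho^{-N})$. In particular, the proportion on $Z$ tends to $0$ with $\|T\|_0$.*

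*Proof.* Let $\varphi$ be the indicator function of the $2\rho$-neighbourhood of $Z$. The volume of $Z$ is finite. By Lelong's inequality, its preimage in Siegel space has volume $\gg\rho^{2N-2}$ in any $\rho$-ball centred on it. Fubini's theorem gives $\int\varphi\ll\rho^2$.

The proportion in question is at most $T\varphi(z')$ for every $z'$ in the $\rho$-ball around $z$. This ball has volume $\gg\rho^{2N}$. Average over it and apply Cauchy–Schwarz. ∎

**Lemma 2.** *Fix a prime $\ell$. If $t\in\mathrm{Sp}_{2g}(\mathbb Z[1/\ell])$ and $\|t\|_\ell$ is large, then $W_t=\{y\in D:T_ty\cap D\neq\emptyset\}$ is small. Moreover,*
$$\min(\lambda_f(y),\lambda_f(y'))\ll_t\lambda_{W_t}(y)\qquad(y'\in T_ty).\tag{4}$$

*Proof.* Take a smooth connected variety dominating $D$ and carrying the family. Since $D$ is Hodge generic, its monodromy is Zariski dense in $\mathrm{Sp}_{2g}$ [An]. The Lie algebra of the $\ell$-adic closure is then a nonzero ideal, so this closure has finite index $i$ in $\mathrm{Sp}_{2g}(\mathbb Z_\ell)$.

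If $W_t=D$, a whole monodromy orbit of branches of $T_t$ maps into $D$. Then for a fixed $z$ in the image of our variety, at least $1/i$ of $T_tz$ lies in $D$. For large $\|t\|_\ell$ this contradicts Lemma 1.

Finally, $\lambda_f(y')\le\lambda_{\mathrm N_{T_t}f}(y)+O(1)$, and the common zeros of $f$ and $\mathrm N_{T_t}f$ lie in $W_t\cup\partial$. This gives (4). ∎

### 2.3. Cusps

*Archimedean places.* Let $\mathfrak F$ be Siegel's fundamental domain. For $\tau=X+iY\in\mathfrak F$, the matrix $Y$ is Minkowski reduced and $Y_{11}\ge\sqrt3/2$. There is a rational $\epsilon>0$ with $Y'\ge\epsilon Y'_{11}I$ for all reduced $Y'$. So $Y-\frac\epsilon2I$ lies in the rational polyhedral cone generated by $I$ and the matrices $Y'-\epsilon Y'_{11}I$. Triangulating this cone, we cover $\mathfrak F$ by finitely many *charts*
$$\tau=\tfrac{i\epsilon}2I+\sum_{k=1}^Nz_kB_k,\qquad \operatorname{Im}z_k\ge0,\quad \operatorname{Re}z_k\text{ bounded},$$
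with $B_k$ integral and positive semidefinite.

In the variables $q_k=e^{2\pi iz_k}$, every form is holomorphic near the closed unit polydisc. By Siegel's $\Phi$-operator, the $s_i$ have no common zero there, and the preimage of $\partial$ is $\{\prod q_k=0\}$. In particular, forms on $\mathfrak F$ are definable in the o-minimal structure $\mathbb R_{\rm an,exp}$.

Put
$$M(\tau)=\begin{pmatrix}Y+XY^{-1}X&XY^{-1}\\Y^{-1}X&Y^{-1}\end{pmatrix},$$
so that $M(\gamma\tau)=\gamma M(\tau)\gamma^{\mathsf t}$ for symplectic $\gamma$. Łojasiewicz's inequality in the charts and reduction theory give, on $\mathfrak F$,
$$b\asymp\|Y\|\asymp\|M(\tau)\|\asymp\Bigl(\min_{0\ne u\in\mathbb Z^{2g}}uM(\tau)u^{\mathsf t}\Bigr)^{-1},\tag{5}$$
$$\lambda_f(y)\ll b(y)+\log^+\bigl(1/\operatorname{dist}(y,D)\bigr).\tag{6}$$
To see (6), suppose $\lambda_f/b$ is large. Then $f$ has a zero within $e^{-\lambda_f/C}$ of $q$, and passing from $q$ to $\tau$ costs a factor $e^{O(b)}$.

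*Finite places.* We use the degeneration theory of [FC, Chs. III–V]. A point $y$ has a period lattice $L_y$, whose rank is the toric rank, and a positive definite monodromy pairing $B_y$. Let $\beta(y)$ be the least $\beta\geq0$ such that the vectors with $B_y(e,e)\le\beta$ span $L_y\otimes\mathbb Q$.

Fix a smooth toroidal compactification. Up to $\mathrm{GL}_g(\mathbb Z)$ we have $B_y=\sum m_kB_k$, where the $B_k$ generate one of finitely many cones and the $m_k$ are the valuations of the boundary equations. The $B_k$ are nonzero, integral and semidefinite, so $m_k\le\beta(y)$. Hence
$$b(y)\ll1+\beta(y).\tag{7}$$

Passing to another self-dual lattice does not change $(L_x\otimes\mathbb Q,B_x)$. The kernel of $\Lambda/n\to L_x/n$ is the orthogonal complement of the toric subspace, which is isotropic. So the point $y\in T_nx$ given by $\Lambda_u$ satisfies
$$L_y\subset L_x\ \text{ if }u\bmod n\text{ is toric},\qquad L_y\supset L_x\ \text{ otherwise},\tag{8}$$
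with index $1$ or $n$ in both cases.

**Lemma 3.** *As the prime $n$ tends to infinity:*

*(a) $T_nb_v(x)=O(1)$ for each $v$.*

*(b) $h(y)\ll\log n$ for all $y\in T_nx$, and $T_nh(x)\gg\log n$.*

*Proof.* (a) Let $v$ be finite. By (8), $\beta(y)\le\beta(x)$ outside a proportion $n^{-g}$ of $T_nx$, and always $\beta(y)\le n^2\beta(x)$. Apply (7). For archimedean $v$, (5) gives
$$T_nb(x)\ll1+n^{-2g}\sum_{u\in\Lambda,\ 0<|u|\le n}\frac{n^2}{|u|^2}\ll1 .$$

(b) Faltings' comparison $|h-wh_F|\ll\log(2+h)$ lets us use the Faltings height $h_F$. Let $A'$ correspond to $\Lambda_u$. The quasi-isogeny between $A$ and $A'$ has degree one, so $h_F(A')-h_F(A)$ is $\log n$ times an average of numbers $\chi$ over places above $n$. Here $\chi$ is the valuation of the index of $\omega_A$ in $\omega_{A'}$ (the lattices of invariant differentials), normalized by $v(n)=1$. Both varieties are quotients of a third by subgroups of order $n$, so $|\chi|\le1$.

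The Hodge–Tate map $\Lambda\otimes\mathcal O_{\mathbb C_n}\to\omega_A$ is functorial, and its cokernel is killed by $n^{1/(n-1)}$ [Fa]. Let $E$ be its image, and let $U$ be the $g$-dimensional kernel of $\Lambda\otimes\overline{\mathbb F}_n\to E\otimes\overline{\mathbb F}_n$. Outside a proportion $O(n^{-g})$ of the lattices, $u\notin U\cup U^\perp$. For such $u$, the image of $\Lambda\cap\Lambda_u$ spans $E$, and the image of $u$ is primitive in $E$. Hence $\chi\ge1-g/(n-1)$. Average over the Galois-stable multiset $T_nx$. ∎

## 3. Small subvarieties contribute little

**Proposition 4.** *Let $W$ be small, let $\mathcal P$ be an infinite set of primes, and let $\varepsilon>0$. There are a product $T$ of operators $T_\ell$ for distinct $\ell\in\mathcal P$, a nonzero form $\Phi$ over $K$, and a rational $a>0$ with $a\deg\Phi\le\varepsilon$, such that at each $v\in\Sigma$,*
$$T\lambda_W\le a\lambda_\Phi+O(b).$$

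*Proof.* We induct on $e=\dim W$, the case $W=\emptyset$ being trivial. Take $\ell\in\mathcal P$ large and put $d=\deg T_\ell$. Let $m(z)$ be the number of points of $T_\ell z$ in $W$. Let $W_k$ and $Z_j$ be the $e$-dimensional geometric components of $W$ and of $T_\ell W$. Let $m_j$ be the generic, hence minimal, value of $m$ on $Z_j$.

*Step 1: the $m_j$ are $o(d)$.* Compute degrees with respect to $\omega^w$ on the moduli stack; they are comparable to projective degrees. Let $\nu_{jk}$ be the generic number of points of $T_\ell z$ in $Z_j$, for $z\in W_k$. Compute the degree of the $e$-dimensional part of the correspondence over $Z_j\times W$ by both projections. This gives
$$m_j\deg Z_j=\sum_k\nu_{jk}\deg W_k,\qquad\text{and hence}\qquad\sum_jm_j\deg Z_j\ll_Wd .$$
Fix points $z_k\in W_k$. For each $j$, some $k$ has $\nu_{jk}\gg_W m_j$. At least $\nu_{jk}m_j$ points of $T_\ell T_\ell z_k$ lie in $W$. Lemma 1 therefore gives $m_{\max}:=\max m_j=o(d)$ as $\ell\to\infty$.

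*Step 2: an auxiliary form.* For $1\le i\le m_{\max}$, the union $Z(i)$ of the $Z_j$ with $m_j\ge i$ is defined over $K$ and has degree $O(d/i)$. A reduced projective variety of pure dimension $e$ and degree $\Delta$ has Hilbert function at most $\Delta\binom{k+e}e$ in degree $k$ [Cha]. That of $\overline S$ is at least $\binom{k+N}N$. Since $N-e\ge2$, a nonzero form $\Psi_i$ of degree $O(\sqrt{d/i})$ vanishes on $Z(i)$. The product $\Psi=\prod\Psi_i$ has degree $O(\sqrt{dm_{\max}})=o(d)$.

*Step 3: comparison of ideals.* Pass to a smooth level cover $\pi_0:\widetilde S\to S$ on which $T_\ell$ splits into maps $\pi_1,\dots,\pi_d$, all étale over the stack. Put $V_i=\pi_i^{-1}W$, with reduced structure. Choose a closed $K$-subvariety $Z'\subset S$ of dimension $<e$ containing the images under $\pi_0$ of the singular locus of $\bigcup V_i$ and of all components of the $V_i$ of dimension $<e$.

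Consider a point of $\widetilde S$ over $z\notin Z'$. The $m(z)$ varieties $V_i$ through it coincide locally, and each of $\Psi_1,\dots,\Psi_{m(z)}$ vanishes on them. So $\pi_0^*\Psi$ lies locally in the product of the ideals of the $V_i$.

On the stack, the equations $P_j$ of $W\cup\partial$ generate an ideal containing $I_W^{C_0}$, where $C_0$ does not depend on $\ell$. The Nullstellensatz on the minimal compactification of $\widetilde S$ now gives
$$T_\ell\lambda_W\le\frac{C_0}d\lambda_\Psi+C_\ell\lambda_{Z'}.$$
Fix $\ell$ with $C_0\deg\Psi/d\le\varepsilon/2$. Apply the induction hypothesis to $Z'$, $\mathcal P\smallsetminus\{\ell\}$ and $\varepsilon/(2C_\ell)$, and apply the resulting operator to the last inequality. By (3) we obtain the claim, with $\Phi$ a product of powers of two forms. ∎

## 4. Reduction to a local estimate

**Proposition 5.** *There are an infinite set of primes $\mathcal P$, an operator $T_0$, a small $W$ and a constant $C$ with the following property. Let $T_1$ be any product of operators $T_\ell$ for distinct $\ell\in\mathcal P$, and put $T_*=T_0T_1$. Then along some infinite sequence of $n\in\mathcal P$, for every $v\in\Sigma$,*
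$$\frac1{\deg(T_*T_n)}\sum_{y\in T_*T_nx,\ y\notin D}\bigl(\lambda_{f,v}(y)-C\lambda_{W,v}(y)\bigr)^+=O_{T_1}(1).\tag{9}$$

It is essential that $W$ and $C$ do not depend on $T_1$.

*Proof of the Theorem.* Choose $T_1$ by Proposition 4 with $\varepsilon=1/(2C)$. By (3), there are $a$ and $\Phi$ with $T_*\lambda_W\le a\lambda_\Phi+O(b)$ and $Ca\deg\Phi\le\frac12$.

Let $X_n$ be the part of $T_nx$ where $\Phi\cdot\mathrm N_{T_*}f\ne0$. It is Galois stable, and by Lemma 1 it has proportion $1-o(1)$. Write $\mathbb E$ for the average over $X_n$. Using (1)–(3), then (9) and Lemma 3(a), and then (1) again, we get
$$\mathbb Eh=\sum_{v\in\Sigma}d_v\,\mathbb E\,T_*\lambda_{f,v}+O(1)\le Ca\sum_{v\in\Sigma}d_v\,\mathbb E\lambda_{\Phi,v}+O(1)\le\tfrac12\mathbb Eh+O(1).$$
But $\mathbb Eh\gg\log n$ by Lemma 3(b). This is a contradiction. ∎

It remains to prove Proposition 5. We may find $W$ and $C$ separately for each place, then take the union of the $W$ and enlarge $C$.

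## 5. Three counting lemmas

Below, $|a|$ is the usual maximum norm of an integer vector. Implied constants are uniform in the parameter $\xi$ of a family.

**Lemma 6.** *Given $k$ and $\delta>0$, there are $e$ and $\kappa$ with the following property. Let $(Z_\xi)$ be a family of sets of dimension $<k$, either definable in $[-1,1]^k$ in an o-minimal structure, or subanalytic in $\mathbb Z_p^k$. Consider the $a\in\mathbb Z^k$ with $|a|\le H$ such that $a/H$ (respectively $a$) is within $H^{-\kappa}$ of $Z_\xi$. These points lie on $O(H^\delta)$ hypersurfaces of degree at most $e$.*

*Proof.* For $k=1$ take $\kappa=2$. Let $k\ge2$. For any $r$, the set $Z_\xi$ is covered by boundedly many maps from subsets of the unit $(k-1)$-cube which have bounded Taylor coefficients and Taylor remainder of order $r$. This is the parametrization theorem of [PW] in the real case and of [CCL] in the $p$-adic case. Cut the domains into $O(H^\delta)$ boxes of size $H^{-\delta/k}$.

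Let $R=\binom{e+k}k$. Consider the determinant of the $R$ monomials of degree $\le e$, evaluated at $R$ points in the image of one box. For large $r$, Taylor expansion bounds it by $O(H^{-B\delta/k})$. Here $B\gg_kR^{k/(k-1)}$ is the sum of the degrees of the first $R$ monomials in $k-1$ variables. Moving the points by $H^{-\kappa}$ changes the determinant by $O(H^{-\kappa})$.

At our rational points, a nonzero determinant has absolute value $\gg H^{-eR}$ in either metric. Since $R^{1/(k-1)}/e\to\infty$, we can choose $e$ and $\kappa$ with $B\delta/k>eR$ and $\kappa>eR$. For large $H$ all these determinants vanish, so the points attached to one box lie on one hypersurface. ∎

**Lemma 7.** *Given $m$ and $\delta>0$, there are $d$ and $\kappa$, depending only on $m$ and $\delta$, with the following property. Let $(X_\xi)$ be an o-minimally definable family in $\mathbb R^m$. The integer points of $X_\xi$ with $|a|\le H$ fall into $O(H^\delta)$ classes, such that any two points of a class are joined by a chain of $O(H^\kappa)$ connected semialgebraic subsets of $X_\xi$ of complexity at most $d$.*

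*Proof.* Rescale by $H$. We treat the points lying on a semialgebraic $k$-cell $Y\subset[-1,1]^m$ of bounded complexity, by induction on $k$. The case $k=0$ is trivial. Some coordinate projection $\pi$ maps $Y$ homeomorphically onto an open subset of $\mathbb R^k$. Put $U=\pi(X_\xi\cap Y)$.

Apply Lemma 6, with $\delta/m$, to the boundary of $U$, obtaining an exponent $\kappa_0$. The points projecting within $H^{-\kappa_0}$ of this boundary lie on $O(H^{\delta/m})$ cells of smaller dimension. Their complexity is bounded independently of the family $(X_\xi)$, and the induction hypothesis applies to them.

The other points project into the set $U'$ of centres of closed cubes of radius $H^{-\kappa_0}$ contained in $U$. The set $U'$ has $O(1)$ connected components. Two points of one component are joined by a chain of $O(H^{k\kappa_0})$ such cubes. Lift these cubes to $Y$. ∎

**Lemma 8.** *Let $\psi_\xi:\mathbb Z_p^m\to\mathbb Q_p$ be a subanalytic family of functions, and let $\delta>0$. Then $|\psi_\xi(a)|_p$ takes $O(H^\delta)$ values on the integer points with $|a|\le H$.*

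*Proof.* We induct on $m$, for all families and all $\delta$. The case $m=0$ is trivial. Write $a=(a',a_m)$. By subanalytic cell decomposition [Cl], on each of finitely many pieces
$$|\psi_\xi(a)|_p^{\,i}=|\eta_\xi(a')|_p\,|a_m-c_\xi(a')|_p^{\,j},$$
with integers $i>0$ and $j$, and subanalytic $\eta$ and $c$. Induction handles the first factor. It also handles the second when $c_\xi(a')\notin\mathbb Z_p$. In the range $[H^{-\kappa},1]$, the quantity $|a_m-c_\xi(a')|_p$ takes $O(\log H)$ values.

The remaining points are within $H^{-\kappa}$ of the graph of $c_\xi$. By Lemma 6 they lie on $O(H^{\delta/3})$ hypersurfaces of bounded degree. Uniformly in its coefficients, a hypersurface splits into finitely many semialgebraic pieces, each mapped injectively to $\mathbb Z_p^{m-1}$ by a coordinate projection. Apply induction to the composites of $\psi_\xi$ with the inverse maps, treating the coefficients as extra parameters. ∎

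## 6. Finite places where the reduction is not a torus

Let $v\in\Sigma$ lie over $p$, and suppose that the abelian part of the reduction of $A$ is nonzero. Let $G_v$ be the decomposition group.

There is a prime $\ell=\ell_v$ such that *no open subgroup of $G_v$ stabilizes a complete flag in $V_\ell A$*. There are two cases.

* If the abelian part is not ordinary, take $\ell=p$. One-dimensional semistable $\mathbb Q_p$-representations have integral Frobenius slopes, whereas $V_pA$ has a non-integral slope.
* If it is ordinary, let $\alpha$ be one of its Frobenius eigenvalues. No positive power of $\alpha$ is real. Take $\ell\ne p$ whose Frobenius in the Galois closure of the CM field $\mathbb Q(\alpha)$ is complex conjugation. Then no positive power of $\alpha$ lies in $\mathbb Q_\ell$.

Let $\mathcal L$ be the finite set of these primes $\ell_v$. Let $\mathcal P$ be the set of primes $n$, not below $\Sigma$, with $n\equiv1+\ell^2 \bmod \ell^3$ for all $\ell\in\mathcal L$. It has positive density.

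Fix $v$ and $\ell=\ell_v$. The $\ell$-part of $|\mathrm{GL}_{2g}(\mathbb F_{\ell'})|$ is bounded, say by $\ell^j$, as $\ell'$ ranges over $(\mathcal L\cup\mathcal P)\smallsetminus\{\ell\}$. So the $\ell^j$-th powers of the elements of a pro-$\ell$ Sylow subgroup of $G_v$ act trivially on all these $V_{\ell'}A$. Their images on $V_\ell A$ contain an open subgroup $U$ of the image of $G_v$.

Let $t_\ell=\operatorname{diag}(\ell^g,\dots,\ell,\ell^{-1},\dots,\ell^{-g})$, in a suitably ordered symplectic basis. Given $R$, we claim that for all large $a$ and all $k\in\mathrm{Sp}_{2g}(\mathbb Z_\ell)$, some $\sigma\in U$ satisfies
$$R<\|t_\ell^{-a}k^{-1}\sigma kt_\ell^a\|_\ell\le\ell^{2ga}.\tag{10}$$
The upper bound is automatic. If the lower bound failed for a sequence $(a,k)$ with $a\to\infty$, a limit point $k$ would make $k^{-1}Uk$ triangular. This contradicts the choice of $\ell$.

Take $R$ large enough for Lemma 2, and then $a$ large enough for all these places. Set
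$$T_0=\prod_{\ell\in\mathcal L}T_{t_\ell^a}.$$
Let $y\in T_*T_nx$. Its lattice has $\ell$-component $kt_\ell^a\Lambda_\ell$ for some $k$. By the above, some $\sigma\in G_v$ satisfies (10) and fixes every other component. So $\sigma y\in T_ty$, for $t$ in a finite list that is independent of $T_1$ and $n$ and to which Lemma 2 applies.

Since $\lambda_{f,v}(\sigma y)=\lambda_{f,v}(y)$, inequality (4) gives $\lambda_f(y)\le C\lambda_W(y)$ with $W=\bigcup W_t$. This proves (9) at $v$ for all large $n\in\mathcal P$.

## 7. Finite places with totally toric reduction

Let $v\in\Sigma$ be such a place, lying over $p$. Fix one of the finitely many $x'\in T_0x$. Let $F/K_v$ be a finite extension over which $x'$ has split toric reduction. Write $\mathcal O$ for its ring of integers, $\pi$ for a uniformizer, and $\nu$ for the size of the residue field.

By Mumford's uniformization [FC], a totally toric point $y$ is given by a symmetric multiplicative period matrix $q_y\in\mathbb G_m^N$, with valuation $B_y$. Forms are evaluated at $y$ by their Fourier expansions, and $\max|s_i(q_y)|=1$.

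Up to $\mathrm{GL}_g(\mathbb Z)$, the form $B_y$ lies in one of finitely many relatively open smooth cones. We fix the cone. In suitable coordinates,
$$|q_1|,\dots,|q_r|<1,\qquad|q_{r+1}|=\dots=|q_N|=1,$$
and $f$ belongs to the Noetherian ring $\mathcal R=\mathcal O[q_{r+1}^{\pm1},\dots,q_N^{\pm1}][[q_1,\dots,q_r]]$.

If $\zeta\in\mathbb G_m^N$ has order $2^j$, then $q\zeta$ is a Hecke translate of $q$ by a unipotent $t$ with $\|t\|_2=2^j$. Fix $j$ large, and let $W$ be the union of the corresponding small sets $W_t$. Every nontrivial subtorus contains such a $\zeta$. Lemma 2 therefore gives:

**(∗)** *If $|f(q\zeta)|\le|f(q)|$ for all torsion points $\zeta$ of some nontrivial subtorus, then $\lambda_f(q)\le C\lambda_W(q)$.*

### 7.1. Points moved by the Galois group

**Lemma 9.** *There are $M$ and $C$ with the following property. Let $z\in\mathbb G_m^N$ be torsion of order prime to $p$, with $z^M\ne1$. If the points $q^{(k)}=qz^{\nu^k-1}$, $k\ge0$, are all conjugate over $F$, then $\lambda_f(q)\le C\lambda_W(q)$.*

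*Proof.* Regard $z$ as a variable with $|z_i|=1$. In the ring
$$\mathcal R'=\mathcal O\langle q_{r+1}^{\pm1},\dots,q_N^{\pm1},z_1^{\pm1},\dots,z_N^{\pm1}\rangle[[q_1,\dots,q_r]],$$
let $I$ be the ideal generated by all the $f(q^{(k)})$. We claim that at each $\overline F$-valued zero of $I$, either $z$ is torsion or some $q^{(k)}$ maps into $W\cup\partial$.

We may assume that $\prod q_i\ne0$ and that $z$ is not torsion. Let $\langle z\rangle$ be the principal-unit part of $z$, and put $q'=q\langle z\rangle^{-1}$ and $\xi=\log z\ne0$. For infinitely many $k$ we have $q^{(k)}=q'\exp(\nu^k\xi)$. So $f(q'\exp(t\xi))$ vanishes identically for small $t$.

Write $f(q'u)=\sum_{\chi\in\mathbb Z^N}c_\chi u^\chi$, where $c_\chi\to0$. Then $\sum c_\chi\langle\chi,\xi\rangle^i=0$ for all $i\ge0$. Polynomials are dense among the continuous functions on a compact subset of a $p$-adic field (Dieudonné–Kaplansky). Approximating indicator functions of shrinking balls, we find that the $c_\chi$ sum to zero on each fibre of $\chi\mapsto\langle\chi,\xi\rangle$.

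Hence $f(q'u)=0$ for all unit points $u$ of the nontrivial subtorus annihilated by $\{\chi:\langle\chi,\xi\rangle=0\}$. This coset contains some $q^{(k)}$, which lies in $W$ by (∗). The claim follows.

The ring $\mathcal R'[1/p]$ is Noetherian and Jacobson, and its maximal ideals are the points of the associated rigid space (see [dJ, §7.1]). Each irreducible component of $V(I)$ is covered by the countably many closed conditions in the claim. By Baire's theorem in a $p$-adic ball around a smooth point, one condition holds on the whole component.

The Nullstellensatz now gives $M$ and $C'$ such that
$$\Bigl(p\,(z_i^M-1)\prod_{k=0}^MP_{j_k}(q^{(k)})\Bigr)^{C'}\in I$$
for every $i$ and every choice of equations $P_{j_k}$ of $W\cup\partial$. At the point in the lemma, some $z_i^M-1$ is a unit, and each of $\lambda_f$ and $\lambda_W$ is constant on the $q^{(k)}$. Take absolute values. ∎

Let $y\in T_1T_nx'$ with $n\in\mathcal P\cap[Q,2Q]$. Let $\mu$ be the product of $n$ and the primes occurring in $T_1$; it is prime to $p$. Functoriality of the uniformization gives
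$$q_y^{\mu^2}=\gamma^*q_{x'}$$
for an integer $g\times g$ matrix $\gamma$, where $\gamma^*$ denotes pullback of bimultiplicative forms. Since $\|B_y\|\ll\beta(y)\ll\mu^2$, we have $|\gamma|\ll\mu^2$. So $|(\gamma,\mu)|\le H:=Q^3$ for large $Q$.

Using compatible prime-to-$p$ roots of $\pi$, write
$$q_y=\pi^{B_y}\,\zeta\,u(\gamma,\mu).$$
Here $\zeta$ is torsion of order prime to $p$. The vector $u(\gamma,\mu)$ consists of principal units of $F$, and it is a fixed locally analytic function on $M_g(\mathbb Z_p)\times\mathbb Z_p^\times$.

Call $y$ *bad* if $\lambda_f(y)>C\lambda_W(y)$, where $C$ is large enough for (∗) and Lemma 9. Apply Lemma 9 twice:

* with $z=\zeta$, using a Frobenius that fixes the roots of $\pi$;
* with $z=\iota(\pi^{B_y})/\pi^{B_y}$, where $\iota$ generates tame inertia.

It follows that a bad $y$ has $\zeta^M=1$ and $MB_y$ integral. So $q_y$ is defined over a fixed finite extension $F'/F$.

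### 7.2. The remaining points

**Lemma 10.** *For every $\delta>0$, the form $B_y$ takes $O(H^{2N\delta})$ values on the bad points with $n\in[Q,2Q]$.*

*Proof.* There are finitely many $\zeta$, so fix one. View $B_y$ as a linear form on the character group $\mathbb Z^N$. Let $\Gamma\subsetneq\mathbb Z^N$ be a saturated subgroup, and consider the bad $y$ with a prescribed restriction $B_y|_\Gamma$.

Group the monomials of $f$ by cosets, writing $f=\sum_{c\in\mathbb Z^N/\Gamma}f_c$. Let $J\subset\mathcal R$ be the ideal generated by the $f_c$, and put $\mathfrak m=(q_1,\dots,q_r)$. The $f_c$ tend to $0$ in the $\mathfrak m$-adic topology. By Artin–Rees, there is a finite set $E_\Gamma$ of cosets whose $f_c$ generate $J$, such that all other $f_c$ lie in $\mathfrak mJ$.

Suppose that $\max_{c\in E_\Gamma}|f_c(q_y)|$ is zero or is attained only once. Then $|f(q_y)|=\max_c|f_c(q_y)|$. Torsion points of the subtorus annihilated by $\Gamma$ multiply each $f_c$ by a root of unity. So (∗) applies, and $y$ is not bad. Thus a bad $y$ satisfies
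$$|f_c(q_y)|=|f_{c'}(q_y)|\ne0\quad\text{for some }c\ne c'\text{ in }E_\Gamma.\tag{11}$$

Choose representatives $\chi_c\in c$. Choose also one form $B\in M^{-1}\mathbb Z^N$ in the cone with the prescribed restriction to $\Gamma$. Then
$$f_c(q_y)=\pi^{\langle\chi_c,B_y-B\rangle}f_c\bigl(\pi^B\zeta\,u(\gamma,\mu)\bigr).$$
Apply Lemma 8 to the norm to $\mathbb Q_p$ of the last factor, with $\pi^B\zeta\in F'^N$ as the parameter. The valuation of that factor takes $O(H^\delta)$ values, uniformly in $B$. By (11), $\langle\chi_c-\chi_{c'},B_y\rangle$ takes $O(H^{2\delta})$ values.

So our set of bad points splits into $O(H^{2\delta})$ subsets. On each, $B_y$ is prescribed on a saturated subgroup of larger rank, drawn from a finite list depending only on $\Gamma$. Start from $\Gamma=0$ and repeat $N$ times. ∎

A bad $y$ lies in $T_nx''$ for one of the finitely many $x''\in T_1x'$. By (8) there are two cases.

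* We have $\det B_y=n^{\pm2}\det B_{x''}$. By Lemma 10 with $\delta$ small, this occurs for only $O(Q^{1/2})$ primes $n\in[Q,2Q]$.
* We have $L_y=L_{x''}$. In a common basis, the entries of $q_y/q_{x''}$ are then $n^2$-th roots of unity in a fixed finite extension of $F$. For large $n$ this forces $y=x''$. Such points either lie on $D$ or contribute $O(1)$ to (9).

Hence (9) holds at $v$, with a uniform bound, for all but $O(Q^{1/2})$ primes $n\in\mathcal P\cap[Q,2Q]$.

## 8. Archimedean places

We use two published results.

* *Ax–Lindemann* [PT]: a germ of algebraic curve in Siegel space that maps into $D$ maps into a positive-dimensional weakly special subvariety of $D$. Since $\mathrm{Sp}_{2g}$ is almost simple, such a subvariety lies in a proper special subvariety of $S$.
* *Hausdorff limits* (see [LS]): a Hausdorff limit of uniformly bounded compact semialgebraic sets of bounded complexity is semialgebraic.

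**Lemma 11.** *For every $d$ there are a small $W$ and a constant $C$ with the following property. For $t\ge1$, every connected semialgebraic set of complexity at most $d$ contained in*
$$\mathfrak F_t=\{\tau\in\mathfrak F:\lambda_f(\tau)>C(t+\lambda_W(\tau))\}$$
*has Euclidean diameter at most $e^{-t}$.*

*Proof.* Let $d'$ bound the complexity of the connected components of intersections of such sets with balls, and of their translates. Work in a chart of §2.3, and let $\rho_0$ be small. For $q$ in the closed polydisc and $0<\rho\le\rho_0$, put
$$\psi(q,\rho)=\inf_Z\ \sup_{z\in Z}|f(\tau+z)|.$$
Here $Z$ runs over the connected semialgebraic sets of complexity at most $d'$ with $0\in Z$ and $\sup_Z|z|=\rho$. The function $f(\tau+z)$ is analytic in $(q,z)$, so $\psi$ is definable in $\mathbb R_{\rm an}$.

Let $E$ be the definable set of $q$ with $\prod q_k\ne0$ such that $\psi$ has lower limit $0$ at $(q,\rho)$ for some $\rho>0$. For $q\in E$, a Hausdorff limit gives a connected semialgebraic set through $\tau$, not a point, on which $f$ vanishes. It contains a Nash arc ending at $\tau$. Complexify the arc and apply Ax–Lindemann. We find that $q$ maps into $D\cap S'$ for some proper special subvariety $S'$.

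The set $E$ is a finite union of connected analytic manifolds, and there are countably many $S'$. By Baire's theorem and analytic continuation, finitely many $S'$ suffice. Let $W$ be the union, over all charts, of these $D\cap S'$ and their conjugates. It is small because $D$ is Hodge generic.

The function $G=e^{-\lambda_W}$ is Lipschitz in $q$ and definable in $\mathbb R_{\rm an}$. By compactness,
$$\inf\{\psi(q,\rho):G(q)\ge\eta,\ \eta\le\rho\le\rho_0\}$$
is positive for each small $\eta>0$. Since $\mathbb R_{\rm an}$ is polynomially bounded, this infimum exceeds $\eta^{C_1}$ for all small $\eta$.

Suppose a set as in the lemma has diameter greater than $e^{-t}$. Take a point $\tau$ in it, and put $\eta=c_1e^{-t}G(\tau)$ with $c_1$ a small constant. The component through $\tau$ of its intersection with the closed $\eta$-ball around $\tau$ reaches the boundary of the ball. So it contains a point $\tau'$ with $|f(\tau')|\ge\eta^{C_1}$. Since $G(\tau')\ll G(\tau)$, we get $\lambda_f(\tau')\ll t+\lambda_W(\tau')$. For large $C$, this contradicts $\tau'\in\mathfrak F_t$. ∎

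Write $x=[\tau]$ at the place $v$. Put $J(\tau)=M(\tau)J_0$, where $J_0$ is the standard symplectic matrix, and write $J=J(\tau)$. Then $J(\gamma\tau)=\gamma J\gamma^{-1}$.

Let $c=\theta/(N+2)$. The *height* of a rational matrix is the maximum of its common denominator and the absolute values of the corresponding numerators. Call $Q$ *exceptional* if some $\alpha\in\mathrm{Sp}_{2g}(\mathbb Q)$ of height at most $Q^7$ satisfies
$$0<\|\alpha J-J\alpha\|\le e^{-Q^c/2}.$$

**Lemma 12.** *There are arbitrarily large $Q$ that are exceptional at no archimedean place.*

*Proof.* Let $\alpha$ have height at most $B$, where $B\ge2$, and suppose $\alpha J\ne J\alpha$. Then
$$\|\alpha J-J\alpha\|\ge\exp(-B^{C_2}).\tag{12}$$
Indeed, otherwise $\alpha\tau$ is extremely close to $\tau$ and different from it. By discreteness, $[\alpha\tau]\ne x$. But $[\alpha\tau]$ is an algebraic point of degree $B^{O(1)}$ and Weil height $O(\log B)$. For large $C_2$ this contradicts Liouville's inequality.

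Fix $k>1$ with $ck>7C_2$, and fix $r$. Consider the scales $Q_i=Q^{k^i}$ for $0\le i\le r$, with $Q$ large. Suppose more than $4g^2$ of them are exceptional at $v$. Their matrices $\alpha_i$ are linearly dependent, so one of them is a combination $\alpha_i=\sum_{j>i}a_j\alpha_j$. By Cramer's rule we may take $|a_j|\le Q_r^{O(1)}$. Then
$$\|\alpha_iJ-J\alpha_i\|\le Q_r^{O(1)}\exp(-Q_i^{ck}/2),$$
contradicting (12). So each place excludes at most $4g^2$ of the scales. Take $r=4g^2[K:\mathbb Q]$. ∎

*Proof of (9) at $v$.* Apply Lemma 7 with $m=4g^2$ and $\delta=1/6$. Let $d$ bound the complexity of the images of its semialgebraic sets under $\gamma\mapsto\gamma\tau$. Take $W$ and $C$ from Lemma 11. They do not depend on $T_1$.

Let $Q$ be large and not exceptional. Put $t=Q^c$ and $H=Q^3$. Call $y$ *bad* if it lies in $T_*T_nx\smallsetminus D$ for some $n\in\mathcal P\cap[Q,2Q]$ and satisfies $\lambda_f(y)>C(t+\lambda_W(y))$.

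*Step 1: there are $O(Q^{1/2})$ bad points.* Write a bad point as $[\gamma\tau]$, with $\gamma\in\mathrm{Sp}_{2g}(\mathbb Q)$ and $\gamma\tau\in\mathfrak F_t$. The denominator $\mu$ of $\gamma$ is $O_{T_1}(Q)$. By (5), $\|M(\gamma\tau)\|\ll\mu^2$, so $\|\gamma\|\ll\mu$. Thus $\mu\gamma$ is an integer point of size at most $H$ in the definable set
$$\{\gamma\in\mathrm{GSp}_{2g}(\mathbb R)^+:\gamma\tau\in\mathfrak F_t\}.$$

Lemma 7 divides these integer points into $O(Q^{1/2})$ classes. If $\gamma$ and $\gamma'$ give points of one class, Lemma 11 yields $|\gamma\tau-\gamma'\tau|\ll H^\kappa e^{-t}$. The matrix $\alpha=\gamma'^{-1}\gamma$ has height at most $Q^7$, and $\|\alpha J-J\alpha\|\le Q^{O(1)}e^{-t}$. Since $Q$ is not exceptional, $\alpha$ commutes with $J$. Hence $\gamma\tau=\gamma'\tau$.

*Step 2: each bad point occurs for only one $n$.* Let $I$ be the $\mathbb Q$-group of self-quasi-isogenies of $A_{\overline K}$ preserving the polarization. Suppose $y$ occurs for two large primes $n\ne n'$, through lattices $\Lambda_1$ and $\Lambda_2$. Then $\Lambda_1=\iota\Lambda_2$ for some $\iota\in I(\mathbb Q)$.

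At $n$, the lattice $\Lambda_1$ therefore agrees with $\iota\Lambda$. Away from $n$, it agrees with one of the finitely many lattices $\Lambda'$ defining $T_*x$. So $\Lambda_1\in I(\mathbb A_f)\Lambda'$. By finiteness of class numbers [Bo], this adelic orbit consists of finitely many $I(\mathbb Q)$-orbits. Thus $y$ lies in a finite set independent of $Q$. No point of that set is bad once $Q$ is large.

*Step 3: the average.* By Steps 1 and 2, all but $O(Q^{1/2})$ primes $n\in\mathcal P\cap[Q,2Q]$ have no bad point. For such $n$, inequality (6) gives, on $T_*T_nx\smallsetminus D$,
$$(\lambda_f-C\lambda_W)^+\ll b+\min\bigl(Q^c,\log^+(1/\operatorname{dist}(\cdot,D))\bigr).$$
The average of $b$ is $O(1)$ by (3) and Lemma 3(a). Apply Lemma 1 to $T_n$ and the finitely many points of $T_*x$. The proportion of points within $\rho$ of $D$ is $O(\max(\rho,Q^{-c})^2)$. So the average of the last term is
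$$\ll\int_0^{Q^c}\bigl(e^{-2u}+Q^{-2c}\bigr)\,du\ll1 .$$
This proves (9) at $v$ for these $n$. ∎

*End of the proof of Proposition 5.* Take $\mathcal P$ and $T_0$ from §6. Combine the sets $W$ and the constants $C$ of §§6–8, none of which depends on $T_1$. Given $T_1$, let $Q\to\infty$ as in Lemma 12. The set $\mathcal P\cap[Q,2Q]$ has $\gg Q/\log Q$ elements, and the places of $\Sigma$ together exclude $O(Q^{1/2})$ of them. Every remaining $n$ satisfies (9) at all $v\in\Sigma$. This proves Proposition 5, and with it the Theorem. ∎
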